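\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title{Abelian relations and product sets on varieties over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be an algebraic relation between three varieties over a finite field, in which the first variable is independent of each of the other two. We show that all dense product sets contain the expected number of points of $V$ if and only if the Galois groups of the three varieties are independent on $V$, and that the error term then has a power saving. In large characteristic we prove that every function which contributes to the count correlates, on a finite cover, with a character of a commutative algebraic group. This solves the Elekes--Szab\'o problem for dense sets, for such relations, in all dimensions.

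As an application, we count collinear triples in arbitrary subsets of a smooth cubic hypersurface.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{}
Let $V,X,Y,Z$ be geometrically irreducible varieties over a finite field $\Fq$ and let $x,y,z$ be morphisms from $V$ to $X,Y,Z$. Write $\E$ for the average over a finite set. For functions $f,g,h$ on $X(\Fq),Y(\Fq),Z(\Fq)$, bounded by $1$, consider
\[\Lambda(f,g,h)=\E_{v\in V(\Fq)}\,f(x(v))\,g(y(v))\,h(z(v)).\]
For indicator functions this counts the points of $V$ in a product set. The Elekes--Szab\'o problem for dense sets asks when $\Lambda(f,g,h)$ is always close to $\E f\cdot\E g\cdot\E h$, and what the obstructions are otherwise.

Tao \cite{T}, after work of Bukh--Tsimerman \cite{BT}, treated the graph of a polynomial in two variables in large characteristic; there $X=Y=Z=\mathbb A^1$. When $V$ is the multiplication table of a group, the answer is given by representation theory, see Gowers \cite{G}. In characteristic zero there is a theory in all dimensions \cite{ES,BB,CPS}. It concerns sets in general position, a condition which dense subsets of varieties of dimension greater than one never satisfy. To our knowledge, the problem for dense sets has been open in higher dimensions.

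In this paper we solve it whenever $(x,y):V\to X\times Y$ and $(x,z):V\to X\times Z$ are dominant. The dimensions are arbitrary. We prove that, in every characteristic,
\[\Lambda(f,g,h)=\E f\cdot\E g\cdot\E h+O(q^{-c})\]
holds over all finite extensions of the base field if and only if the map
\[G_V\longrightarrow G_X\times G_Y\times G_Z\]
between the absolute Galois groups of the geometric function fields is surjective (Theorem \ref{equi}). Thus equidistribution for all sets follows from equidistribution for the sets which appear in the Chebotarev density theorem.

The criterion comes from an inverse theorem (Theorem \ref{inverse}). In large characteristic, if $|\Lambda(f,g,h)|\geq\delta\geq q^{-c}$, then on a cover $X'$ of $X$ of bounded complexity the function $f$ has correlation $\delta^{O(1)}$ with $\chi\circ\alpha$. Here $\alpha$ is a morphism from $X'$ to a commutative algebraic group $A$, which occurs in an identity
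\[\alpha(x)+\beta(y)+\gamma(z)=0\]
between algebraic functions on $V$, and $\chi$ is a character of $A(\Fq)$.

As an application, we show that any three subsets of a smooth cubic hypersurface of dimension $n\geq2$ contain the expected number of collinear triples. In particular, a subset with no three points on a line has $O(q^{n-c})$ elements (Corollary \ref{cubic}). Collinearity on cubic surfaces in characteristic zero is studied in \cite{BDZ}.

\subsection{}
The Cauchy--Schwarz inequality shows that a long product of copies of $f$ correlates with a function of the two end points of a walk on $V$. We freeze variables until the dimension of the correlating data is minimal. This forces the abelian group configuration of Hrushovski, in the form given in \cite{BHM,CPS}. The finite covers created along the way are then separated, using purity for the Brauer group, so that Fourier analysis applies.

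The use of ultraproducts and of a regularity lemma is taken from \cite{T}. Lemma \ref{regularity} is a Galois-theoretic form of Tao's algebraic regularity lemma; see also \cite{PS,CL}. The specialization argument in its proof is familiar from \cite{CH}.

\section{Abelian relations}
\subsection{}\label{notation}
Let $F$ be a perfect field, let $k$ be its algebraic closure, and let $\Omega$ be an algebraically closed field of infinite transcendence degree over $k$. Varieties are quasi-projective and geometrically irreducible. A \emph{cover} of a variety is a variety with a dominant generically finite morphism to it. A variety has \emph{complexity} at most $M$ if it is given in $\mathbb P^M$ by at most $M$ equations and inequations of degree at most $M$. Morphisms and group laws are measured by their graphs.

All subfields of $\Omega$ below contain $F$ and are perfect. In particular $F(t)$ denotes the perfect closure of the field generated by a tuple $t$. We write $\acl(t)$, or $\bar K$ for a field $K$, for the algebraic closure in $\Omega$, and $\dim(s/t)$ for the transcendence degree of $F(s,t)$ over $F(t)$. We say that $s$ and $u$ are \emph{independent over $t$} if $\dim(s/t,u)=\dim(s/t)$. In this case $\acl(s,t)\cap\acl(u,t)=\acl(t)$. The existence of a smallest field of definition for the locus of $s$ gives the following fact.
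\begin{enumerate}
\item[(D)] If $s$ is independent from a field $L$ over each of two algebraically closed subfields $L_1,L_2\subset L$, then it is independent from $L$ over $L_1\cap L_2$.
\end{enumerate}
A subfield $K_1\subset K$ is \emph{closed} in $K$ if $K\cap\bar K_1=K_1$. If $K_1,K_2$ are closed in $K$, then $\bar K_1\cap\bar K_2$ is algebraic over $K_1\cap K_2$, as one sees from minimal polynomials over $K$.

\begin{definition}
An \emph{admissible triple} over $F$ is a variety $V$ with morphisms $x,y,z$ to varieties $X,Y,Z$ such that $(x,y)$ and $(x,z)$ are dominant. We fix a generic point $v\in V(\Omega)$ and denote its images by $x,y,z$ as well.

(1) An \emph{abelian relation} consists of a connected commutative algebraic group $A$ over $k$ and points
\[\alpha\in A(\acl(x)),\quad\beta\in A(\acl(y)),\quad\gamma\in A(\acl(z))\quad\text{with}\quad\alpha+\beta+\gamma=0.\]
It is \emph{trivial} if $\alpha\in A(k)$. A point $\alpha$ which occurs in this way is called \emph{abelian} for $v$. A morphism from a cover $X'$ of $X$ to $A$ is abelian if its value at some generic point of $X'$ above $x$ is abelian.

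(2) Put $G_V=\Gal(\acl(v)/k(v))$, $G_X=\Gal(\acl(x)/k(x))$, and similarly for $Y$ and $Z$. The triple is \emph{Galois independent} if $G_V\to G_X\times G_Y\times G_Z$ is surjective. Equivalently, for all covers $X',Y',Z'$ over $k$, the pull-back of $X'\times Y'\times Z'$ to $V_k$ has only one irreducible component which dominates $V_k$.
\end{definition}

\begin{example}
(1) If $\alpha,\beta,\gamma$ are morphisms on $X,Y,Z$ defined over $\Fq$, then $\Lambda(\chi\alpha,\chi\beta,\chi\gamma)=1$ for every character $\chi$ of $A(\Fq)$. This happens for collinear triples on a plane cubic curve.

(2) Let $V=\mathbb A^2$ and $(x,y,z)=(s^2,t^2,(s+t)^2)$. The abelian relation $s+t-(s+t)=0$ is defined only on covers.
\end{example}

\subsection{}
The following two lemmas will be used later.

\begin{lemma}\label{special}
Let $k_0\subset L$ be algebraically closed fields, let $t$ be independent from $L$ over $k_0$, and let $S\subset\acl(L,t)$ be finite. Given finitely many algebraically closed fields $L_i$ between $k_0$ and $L$, there is an $L$-algebra homomorphism $L[S]\to L$ which maps $S\cap\acl(L_i,t)$ into $L_i$ for every $i$.
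\end{lemma}
\begin{proof}
We may assume that the coordinates of $t$ are algebraically independent over $L$. For each $s\in S\cap\acl(L_i,t)$ choose a non-zero polynomial over $L_i[t]$ which vanishes at $s$. The image of $\operatorname{Spec}L[S,t]$ in $\operatorname{Spec}L[t]$ contains a dense open set. Hence it contains a $k_0$-point at which none of the leading coefficients vanishes. Take an $L$-point above it.
\end{proof}

We refer to this as \emph{specializing $t$ over $k_0$}. When $S$ consists of the affine coordinates of points of an algebraic group over $k$, it preserves the linear relations between these points.

\begin{lemma}\label{lang}
If an admissible triple over a finite field is Galois independent, then all its abelian relations are trivial.
\end{lemma}
\begin{proof}
Given a relation, replace $x,y,z,v$ by $(x,\alpha),(y,\beta),(z,\gamma),(v,\alpha,\beta,\gamma)$. This replaces $G_X,G_Y,G_Z$ by open subgroups and $G_V$ by the inverse image of their product, so surjectivity is preserved. We may assume that $X$ is smooth, that $\alpha$ is a morphism, and that everything is defined over a finite field $F'$.

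The Lang isogeny is an $A(F')$-torsor over $A$. Its pull-backs by $\alpha,\beta,\gamma$ give homomorphisms from $G_X,G_Y,G_Z$ to $A(F')$ whose sum vanishes on $G_V$. Hence each of them vanishes, and the torsor over $X$ is geometrically trivial. Its Frobenius element at $t\in X(F')$ is $\alpha(t)$, so $\alpha$ is constant on $X(F')$. Since $F'$ can be arbitrarily large, $\alpha$ is constant.
\end{proof}

\section{Averages over function fields}\label{averages}
\subsection{}
Fix prime powers $q_n$, real numbers $\delta_n$ with $q_n^{-1/n}\leq\delta_n\leq1/2$, and a non-principal ultrafilter. From now on $F$ is the ultraproduct of the fields $\mathbb F_{q_n}$, and $q,\delta$ are the corresponding hyperreal numbers. The field $F$ is perfect, and Frobenius is a topological generator of $\Gal(k/F)=\hat{\mathbb Z}$. A variety over $F$ or $k$ comes from a sequence of varieties of bounded complexity, and this correspondence respects dimension, irreducible components and dominance.

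A hypercomplex number $r$ is \emph{large} if $|r|\geq\delta^N$ for some standard $N$. It is \emph{negligible} if $|r|\leq q^{-\epsilon}$ for some standard $\epsilon>0$. We write $r\approx r'$ if $r-r'$ is negligible; in this case $r$ is large if and only if $r'$ is. A large finite sum has a large term.

A \emph{function field} is a field $K=F(t)$ in which $F$ is closed. The locus $P$ of $t$ is a variety, called a model of $K$. A \emph{function on $K$} is an internal function on $P(F)$, bounded by a standard constant, for some model $P$. It also defines a function on every function field containing $K$. We denote its average over $P(F)$ by $\E_K$. By the Lang--Weil estimate \cite{LW}, this is independent of the model up to a negligible error. The same estimate, applied to geometrically irreducible fibres, gives the first two of the following properties.
\begin{enumerate}
\item[(A1)] Let $K_0$ be closed in $K$. The averages of a function $\phi$ on $K$ over the fibres form a function $\E(\phi|K_0)$ on $K_0$, and $\E_K\phi\psi\approx\E_{K_0}\E(\phi|K_0)\psi$ for $\psi$ on $K_0$.
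\item[(A2)] If moreover $L\supset K_0$ is a function field independent from $K$ over $K_0$, then $KL$ is a function field, $L$ is closed in it, and $\E_{KL}\phi\psi\approx\E_L\E(\phi|K_0)\psi$ for $\psi$ on $L$.
\item[(A3)] Let $N$ be a finite extension of $kK$ which is Galois over $K$. Let $\sigma$ run over the $[N:kK]$ elements of $\Gal(N/K)$ which induce Frobenius on $k$. Then each $N^\sigma$ is a function field with $kN^\sigma=N$, and $\E_K\phi$ is the mean of the numbers $\E_{N^\sigma}\phi$, up to a negligible error.
\end{enumerate}
For (A3), take an \'etale Galois cover of $P_k$ with field $N$. Each of its points above an $F$-point of $P$ is rational for exactly one of the $F$-structures defined by the elements $\sigma$. Note also that $(N_1N_2)^\sigma=N_1^\sigma N_2^\sigma$ for $\sigma$-stable subfields $N_1,N_2$ containing $k$.

By (A1) and (A2), the Cauchy--Schwarz inequality takes the following form.
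\begin{enumerate}
\item[(CS)] Let $K_0$ be closed in $K$, and suppose that $\E_K\phi\psi$ is large for some $\psi$ on $K_0$. Let $(K',\phi')$ be a conjugate of $(K,\phi)$ over $\bar K_0$, independent from $K$ over $K_0$. Then $\E_{KK'}\phi\overline{\phi'}$ is large.
\end{enumerate}

\subsection{Correlation of two functions}
Let $K_1,K_2\subset K$ be function fields, let $g$ and $h$ be functions on $K_1$ and $K_2$, and put $W=\bar K_1\cap\bar K_2$.

\begin{lemma}\label{regularity}
Assume that $K_1$ and $K_2$ are independent over $W$.

(1) We have $\E_Kgh\approx\E_Lgh$, where $L=K\cap\bar K_1\bar K_2$.

(2) Suppose that $\E_Kgh$ is large. Then there is a function field $K'$, finite over $K$, such that with $K_i'=K'\cap\bar K_i$ and $K_0'=K'\cap W$ the numbers
\[\E_{K_1'}\,g\,\E(h|K_0')\approx\E_{K_2'}\,\E(g|K_0')\,h\]
are large. Here the fibre averages are taken from $K_2'$ and $K_1'$ respectively.
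\end{lemma}
\begin{proof}
Choose finite extensions $N_i$ of $kK_i$, Galois over $K_i$, with $L\subset N_1N_2$, and put $N=KN_1N_2$. The field $\bar K_1\bar K_2$ is Galois over $L$, so it is linearly disjoint from $K$ over $L$. Hence $\Gal(N/K)=\Gal(N_1N_2/L)$, and for $K'=N^\sigma$ we have
\[K'\cap\bar K_1\bar K_2=(N_1N_2)^\sigma=K_1'K_2'.\]
By (A2) and (A3), both assertions follow once we know that $\E_{K'}gh\approx\E_{K_1'K_2'}gh$ for every $\sigma$.

We drop the primes. By (A1) we may assume that $K$ is finite over $K_1K_2$. Let $\nu$ be the function on $K_1K_2$ which counts the $F$-points in the fibres of a model of $K$. We must show that $\E_{K_1K_2}(\nu-1)gh$ is negligible. Take copies $K_1^0,K_1^1,K_2^0,K_2^1$ of $K_1$ and $K_2$ which are independent over $K_0$, and let $R$ be their compositum. For $a,b\in\{0,1\}$ let $K^{ab}\supset K_1^aK_2^b$ be a copy of $K$, with counting function $\nu^{ab}$. After two applications of the Cauchy--Schwarz inequality it remains to prove that
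\[\E_R\prod_{a,b}(\nu^{ab}-1)\approx0.\]

For this it suffices that every subproduct of $\prod\nu^{ab}$ has average $\approx1$. Such a subproduct counts the points of a fibre product of covers, so we need this fibre product to be geometrically irreducible over the generic point. By symmetry it is enough to check that the minimal polynomial $\mu$ of a primitive element of $K^{00}$ over $K_1^0K_2^0$ remains irreducible over $R^*=\bar K^{01}\bar K^{10}\bar K^{11}$.

The coefficients of a monic factor of $\mu$ lie in $\bar K^{00}\cap R^*$. Write such an element as a quotient of two sums of products of elements of $\bar K^{01},\bar K^{10},\bar K^{11}$. Specialize the generators of $K_1^1K_2^1$ over $W$, including the inverse of the denominator in the set $S$ of Lemma \ref{special}. This shows that the element lies in $\bar K_1^0\bar K_2^0$. Over that field $\mu$ is irreducible, because $K\cap\bar K_1\bar K_2=K_1K_2$.
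\end{proof}

The next lemma makes no assumption of independence.

\begin{lemma}\label{intersection}
Suppose that $\E_Kgh$ is large. Then there are a function field $K_1'$, finite over $K_1$, and a function $u$ on $K_1'\cap W$, such that $W$ is algebraic over $K_1'\cap W$ and $\E_{K_1'}gu$ is large.
\end{lemma}
\begin{proof}
Keep $K_1,g,W$ fixed. Among all $(K,K_2,h)$ with $\bar K_1\cap\bar K_2=W$ and $\E_Kgh$ large, choose one for which $\dim(K_1/K_2)$ is maximal. We may assume that $K_2$ is closed in $K$. Let $\tau$ be an automorphism of $\Omega$ over $\bar K_2$ such that $\tau K$ is independent from $K$ over $K_2$. Then $\bar K_1\cap\tau\bar K_1=W$. By (CS) the field $\tau K_1$ is another candidate for $K_2$, so equality holds in
\[\dim(K_1/\tau K_1)\geq\dim(K_1/K_2,\tau K_1)=\dim(K_1/K_2).\]
By (D), $K_1$ is independent from $K_2$ over $\bar K_2\cap\tau\bar K_1=\tau W=W$. Now apply Lemma \ref{regularity} (2).
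\end{proof}

\section{Construction of the group}\label{group}
In this section $V$ is an admissible triple over $F$, and $f,g,h$ are functions for which $\Lambda(f,g,h)$ is large. We enlarge the tuples $x,y,z$ so that $F(x),F(y),F(z)$ are closed in $F(v)$. This replaces $X,Y,Z$ by covers and does not change the abelian relations. Put $D=\dim V$.

\subsection{Walks}
A \emph{walk} of length $m$ is a sequence $v_1,\dots,v_m$ of generic points of $V$, together with points $p_0,\dots,p_m$, such that
\[(p_{i-1},p_i)=\begin{cases}(y(v_i),z(v_i))&\text{for odd }i,\\(z(v_i),y(v_i))&\text{for even }i,\end{cases}\]
and $v_{i+1}$ is independent from $v_1,\dots,v_i$ over $p_i$. Put $x_i=x(v_i)$ and $x_I=(x_i)_{i\in I}$. Walks have the following properties.
\begin{enumerate}
\item[(W1)] The tuples $(v_i)_{i\leq j}$ and $(v_i)_{i>j}$ are independent over $p_j$.
\item[(W2)] The points $x_1,\dots,x_m$ are independent.
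\item[(W3)] The field $W=\acl(p_{i-1})\cap\acl(p_i)$ does not depend on $i$.
\end{enumerate}
The first follows from transitivity of independence, and the second from admissibility. The third holds because $\acl(y)\cap\acl(z)$ is the algebraic closure of $F(y)\cap F(z)$, and $v_i,v_{i+1}$ are conjugate over $F(p_i)$.

By (A2), $F(v_1,\dots,v_m)$ is a function field in which $F(p_m)$ is closed. Applying (CS) over $F(p_m)$ doubles the length of the walk. Hence, for every power $m\geq2$ of two, there are $f_i\in\{f,\bar f\}$ such that
\begin{equation}\label{walk}
\E_{F(v_1,\dots,v_m)}\ g(p_0)\,\overline{g(p_m)}\prod_{i=1}^mf_i(x_i)\quad\text{is large}.
\end{equation}
We fix such an $m\geq4^{2D+1}(D+2)$. Write $f_I=\prod_{i\in I}f_i(x_i)$, and let $I^c$ be the complement of $I$ in $\{1,\dots,m\}$.

\begin{lemma}\label{forget}
Let $I\subset\{1,\dots,m\}$, and let $l_i$ be the tuple formed by $p_0$ and the $x_r$ with $r\leq i$, $r\notin I$. If $I$ has more than $D$ elements $r\leq i$, then $l_i$ and $p_i$ are independent over $W$.
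\end{lemma}
\begin{proof}
Put $c_i=\dim l_i-\dim(l_i/p_i)=\dim p_i-\dim(p_i/l_i)$. Then $\dim W\leq c_i\leq D$, and we must show that $c_i=\dim W$. By (W1), $\dim(l_{r-1}/v_r)=\dim(l_{r-1}/p_{r-1})$. If $r\notin I$, the independence of $x_r$ and $p_r$ gives
\[c_r=\dim(p_r/x_r)-\dim(p_r/l_{r-1},x_r)=\dim(l_{r-1}/x_r)-\dim(l_{r-1}/x_r,p_r)\leq c_{r-1}.\]
If $r\in I$, then $l_r=l_{r-1}$ and again $c_r\leq c_{r-1}$. In the case of equality, $l_r$ is independent from $v_r$ both over $p_{r-1}$ and over $p_r$. Then it is independent from $v_r$ over $W$ by (D), so $c_r=\dim W$. Since the sequence can drop at most $D$ times, the lemma follows.
\end{proof}

\subsection{A minimal correlation}
Let $I\subset\{1,\dots,m\}$ and let $Q$ be an algebraically closed subfield of
\[\acl(x_I)\cap\acl(p_0,p_m,x_{I^c}).\]
We call $(I,Q)$ \emph{correlating} if there are a function field $K$, finite over $F(x_I)$, and a function $u$ on $K\cap Q$, such that $Q$ is algebraic over $K\cap Q$ and $\E_Kf_Iu$ is large.

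By \eqref{walk} and Lemma \ref{intersection}, there is a correlating pair with $I=\{1,\dots,m\}$ and $\dim Q\leq2D$. For a correlating pair $(I,Q)$ and $J\subset I$ put
\[Q_J=\acl(x_J)\cap\acl(Q,x_{I\setminus J}).\]
Lemma \ref{intersection}, applied to the functions $f_J$ and $f_{I\setminus J}u$, shows that $(J,Q_J)$ is correlating. By (W2),
\[\dim Q_J=\dim(Q_J/x_{I\setminus J})\leq\dim(Q/x_{I\setminus J})\leq\dim Q.\]
If $\dim Q_J<\dim Q$ for some $J$ with $|J|\geq|I|/4$, we replace $(I,Q)$ by $(J,Q_J)$. After at most $2D$ steps we reach a correlating pair $(I,Q)$ with $|I|\geq4(D+2)$ such that, with $e=\dim Q$,
\begin{equation}\label{minimal}
\dim Q_J=e\quad\text{and}\quad\acl(Q_J,x_{I\setminus J})=\acl(Q,x_{I\setminus J})\qquad\text{whenever }|J|\geq|I|/4.
\end{equation}
We fix this pair. Split $I$ into consecutive blocks $I_1<I_2<I_3$, each of size at least $|I|/4$. Put $Q_i=Q_{I_i}$ for $i=1,2,3$ and $Q_4=Q$.

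We shall use the abelian group configuration theorem.

\begin{thm}[{\cite{CPS}; see also \cite[Appendix C]{BHM}}]\label{configuration}
Let $Q_1,\dots,Q_4$ be algebraically closed subfields of $\Omega$ of transcendence degree $e$ over $k$. Suppose that any three are independent, that each is algebraic over the other three, and that $\acl(Q_i,Q_j)\cap\acl(Q_r,Q_s)$ has transcendence degree $e$ whenever $\{i,j,r,s\}=\{1,2,3,4\}$. Then there are a connected commutative algebraic group $A$ over $k$ of dimension $e$ and points $b_i\in A(\Omega)$ with
\[\acl(b_i)=Q_i,\qquad b_1+b_2+b_3+b_4=0.\]
\end{thm}

This is the theorem on abelian $4$-gons in \cite{CPS}, for the theory of algebraically closed fields. There the group is obtained after an independent extension of the base field. One returns to $k$ by spreading out and passing to a general $k$-point.

\begin{lemma}\label{hypotheses}
The fields $Q_1,\dots,Q_4$ satisfy the hypotheses of Theorem \ref{configuration}.
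\end{lemma}
\begin{proof}
Put $t_i=x_{I_i}$. These three tuples are independent, which allows us to compute the intersections below one block at a time. By \eqref{minimal},
\[Q\subset\acl(Q_1,t_2,t_3)\cap\acl(t_1,Q_2,t_3)\cap\acl(t_1,t_2,Q_3)=\acl(Q_1,Q_2,Q_3).\]
Also by \eqref{minimal}, $Q$ is independent from any two of the $t_i$. So any three of the four fields are independent, and together they have transcendence degree $3e$.

Let $J=I_1\cup I_2$. Then $Q_J\subset\acl(Q_1,Q_2,t_3)\cap\acl(t_1,t_2)=\acl(Q_1,Q_2)$. On the other hand
\[Q\subset\acl(Q_J,t_3)\cap\acl(x_J,Q_3)=\acl(Q_J,Q_3).\]
Comparing dimensions gives $\acl(Q,Q_3)=\acl(Q_J,Q_3)$. Thus $\acl(Q_1,Q_2)\cap\acl(Q_3,Q_4)$ contains $Q_J$, and its transcendence degree is at most $2e+2e-3e=e$. The other two cases are the same.
\end{proof}

We fix $A$ and $b_1,\dots,b_4$ as in Theorem \ref{configuration}. The next lemma relates them to a single step of the walk.

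\begin{lemma}\label{local}
We have $b_2=\sum_{j\in I_2}\alpha_j$, where $\alpha_j\in A(\acl(x_j))$ is abelian for $v_j$.
\end{lemma}
\begin{proof}
Let $j\in I_2$, $J=I_1\cup\{j\}$ and $t=x_{I\setminus J}$. By \eqref{minimal}, $\acl(Q_J,t)=\acl(b_1+b_2,t)$. Choose an automorphism $\tau$ of $\Omega$ over $\acl(x_J)$ such that $t'=\tau t$ is independent from $x_I$. Then $b_1+\tau b_2$ is algebraic over $(Q_J,t')$, and hence over $(b_1+b_2,t,t')$. So $d=b_2-\tau b_2$ is algebraic both over $(b_1+b_2,t,t')$ and over $(x_j,t,t')$. The point $b_1$, and therefore $b_1+b_2$, is generic in $A$ over $(x_j,t,t')$. It follows that $d\in A(\acl(t,t'))$.

Since $b_2$ is algebraic over $(x_j,t)$, the point $\tau b_2$ is algebraic over $(x_j,t')$. Specializing $t'$ over $k$ in $b_2=\tau b_2+d$, we find $\alpha_j\in A(\acl(x_j))$ such that $b_2-\alpha_j$ is algebraic over $x_{I\setminus\{j\}}$. Then $b_2-\sum\alpha_j$ is algebraic over $x_{I_2}$ and over $x_{I\setminus\{j\}}$ for each $j\in I_2$. By (W2) it is constant, and we absorb it in one of the $\alpha_j$.

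Now fix $j\in I_2$. We have
\[\alpha_j+a+a'+b_4=0,\qquad a=b_1+\sum_{i<j}\alpha_i,\qquad a'=b_3+\sum_{i>j}\alpha_i.\]
Let $l$ consist of $p_0$ and the $x_i$ with $i<j$, $i\notin I$. Let $l'$ consist of $p_m$ and the $x_i$ with $i>j$, $i\notin I$. Then $b_4$ is algebraic over $(l,l')$. The point $a$ is algebraic over $(v_i)_{i<j}$, and by the relation it is also algebraic over $l$ and $(v_i)_{i\geq j}$. By (W1) it is algebraic over $(l,p_{j-1})$. In the same way $a'$ is algebraic over $(l',p_j)$.

Both $I_1$ and $I_3$ have more than $D$ elements. By Lemma \ref{forget} and (W1), $l$ is independent from $(v_i)_{i\geq j}$ over $W$. The same argument for the reversed walk shows that $l'$ is independent from $v_j$ over $W$. So $(l,l')$ is independent from $v_j$ over $W$. Specializing $(l,l')$ over $W$ fixes $\alpha_j$, takes $a+b_4$ into $A(\acl(p_{j-1}))$, and takes $a'$ into $A(\acl(p_j))$. The result is an abelian relation for $v_j$.
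\end{proof}

\section{Characters}
\subsection{Covers of a commutative group}\label{covers}
In this subsection $F$ has characteristic zero. Let $B$ be a connected commutative algebraic group over $F$, let $H\subset B^4$ be the kernel of the sum, and let $b=(b_1,\dots,b_4)$ be a generic point of $H$. A prime divisor of $H_k$ is \emph{vertical} if it is the inverse image of a divisor under one of the four projections $\pr_i$.

By \emph{dividing by $n$} we mean replacing $b$ by a point $b'\in H$ with $nb'=b$. This does not change any of the fields $\acl(b_S)$, $S\subset\{1,2,3,4\}$. A connected commutative group over $\mathbb C$ is homotopy equivalent to a compact torus. Hence every connected \'etale cover of $B_k$ or $H_k$ is dominated by multiplication by some $n$, and multiplication by $n$ induces zero on $H^2(B_k,\mu_n)$. We also use purity of the branch locus and the K\"unneth formula for $\pi_1$ \cite{SGA1}.

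\begin{lemma}\label{separate}
We have
\[\bigcap_{|S|=2}\acl(b_S)\acl(b_{S^c})=\acl(b_1)\acl(b_2)\acl(b_3)\acl(b_4),\]
where $S^c$ is the complement of $S$ in $\{1,2,3,4\}$.
\end{lemma}
\begin{proof}
Let $\mathcal G$ be the absolute Galois group of $k(b)$, and let $\mathcal G^S$ be the normal subgroup which fixes $\acl(b_S)$. Let $N$ be a finite Galois extension of $k(b)$ in the left hand side, with group $\Gamma$. We must show that $\mathcal R=\bigcap_i\mathcal G^{\{i\}}$ has trivial image in $\Gamma$. For $|S|=2$ the group $\mathcal G^S\cap\mathcal G^{S^c}$ has trivial image, so the images of $\mathcal G^S$ and $\mathcal G^{S^c}$ commute. Dividing does not change $\mathcal R$. We may therefore assume that $\Gamma$ is generated by the inertia groups at the prime divisors of $H_k$. Further division then leaves $\Gamma$ unchanged.

\emph{Ramification.} If a prime divisor dominates $B^S$, its inertia groups lie in $\mathcal G^S$. Suppose that $N$ is ramified along it. Then, for each of the three partitions $S\sqcup S^c$ into pairs, the divisor is pulled back from $B^S$ or from $B^{S^c}$. So it is stable under three subgroups $H\cap B^T$, with one pair $T$ from each partition. These three pairs form a star or a triangle. In the first case the subgroups generate $H$, which is impossible. In the second case they generate the kernel of some $\pr_i$. Thus the divisor is vertical.

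Let $\Gamma_i$ be the subgroup generated by the inertia groups at divisors pulled back by $\pr_i$. It lies in the image of $\mathcal G^S$ for every pair $S$ with $i\notin S$. Hence the $\Gamma_i$ commute with each other, and $\Gamma=\Gamma_1\Gamma_2\Gamma_3\Gamma_4$.

\emph{Projective factors.} An irreducible complex representation $\rho$ of $\Gamma$ is therefore a tensor product of representations of the $\Gamma_i$. The $i$-th factor defines a projective representation $\bar\rho_i$ of $\Gamma$ which is trivial on $\Gamma_j$ for $j\neq i$. So $\bar\rho_i$ is a representation of
\[\pi_1(\pr_i^{-1}U)=\pi_1(U)\times\pi_1(B_k^2)\]
for some dense open $U\subset B_k$. After dividing it is trivial on the second factor, and so it factors through $\mathcal G_i=\Gal(\acl(b_i)/k(b_i))$.

Let $c_i\in H^2(\mathcal G_i,\mathbb C^\times)\simeq\operatorname{Br}k(b_i)$ be the obstruction to lifting $\bar\rho_i$ to a linear representation with finite image. Since $\rho$ is linear, $\sum\pr_i^*c_i=0$. Take the residue along $\pr_i^{-1}E$, where $E$ is a prime divisor of $B_k$. The three other classes have no residue there, and $\pr_i^{-1}E\simeq E\times B^2_k$. Hence $c_i$ has no residue along $E$. By purity for the Brauer group \cite[\S3.7]{CTS}, a class with no residues lies in $H^2(B_k,\mathbb G_m)$. Being torsion, $c_i$ comes from some $H^2(B_k,\mu_n)$, and it vanishes after dividing by $n$. We obtain
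\[\rho=\lambda\otimes\rho_1\otimes\rho_2\otimes\rho_3\otimes\rho_4,\]
where $\rho_i$ is a representation of $\mathcal G_i$ with finite image, and $\lambda$ is a character of $\mathcal G$ of finite order which is ramified only along vertical divisors.

\emph{The remaining character.} The character $\lambda$ corresponds to the $n$-th root of a rational function $\phi$ with $\operatorname{div}\phi\equiv\sum\pr_i^*E_i$ modulo $n$, for some divisors $E_i$ on $B_k$. The group $\operatorname{Pic}(B_k)/n$ embeds in $H^2(B_k,\mu_n)$. So after dividing by $n$ we have $E_i\equiv\operatorname{div}\phi_i$ modulo $n$, with $\phi_i\in k(b_i)^\times$. The $n$-th root of $\phi/\prod\phi_i$ defines an \'etale cover of $H_k$, on which $\mathcal R$ acts trivially. Thus $\lambda$, and hence $\rho$, is trivial on $\mathcal R$.
\end{proof}

\begin{lemma}\label{fourier}
Let $L$ be a function field which is finite over $F(b)$. For $i=1,\dots,4$ let $\psi_i$ be a function on a subfield $L_i\subset L$ which is finite over $F(b_i)$. Suppose that $\E_L\psi_1\psi_2\psi_3\psi_4$ is large. Then there are a function field $L_2'$, finite over $L_2$, an integer $n\geq1$, a point $a\in B(L_2')$ with $na-b_2\in B(k)$, and an internal character $\chi$ of $B(F)$, such that $\E_{L_2'}\psi_2\,\chi(a)$ is large.
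\end{lemma}
\begin{proof}
The fields $L_1L_2$ and $L_3L_4$ are independent over $\acl(b_1+b_2)$, and similarly for the other two partitions. We apply Lemma \ref{regularity} (1) three times and then Lemma \ref{separate}. This reduces us to the case $L\subset N=N_1N_2N_3N_4$, where $N_i$ is a finite extension of $kL_i$ which is Galois over $F(b_i)$.

Choose $n$ and $b'\in H$ with $nb'=b$, such that the largest subextension of $N_i$ unramified over $B_k$ lies in $k(b_i')$. Replace $N_i$ by $N_i(b_i')$. It is still Galois over $F(b_i)$, and $\Gal(N_i/k(b_i'))$ is now generated by inertia groups. The inertia group at $\pr_i^{-1}E$ maps onto the inertia group at $E$, and it acts trivially on $N_j$ for $j\neq i$. Therefore
\begin{equation}\label{product}
\Gal(N/k(b'))=\prod_i\Gal(N_i/k(b_i')).
\end{equation}

By (A3), $\E_{N^\sigma}\prod\psi_i$ is large for some $\sigma$. Put $L_i'=N_i^\sigma$. The point $\sigma b_i'-b_i'$ is killed by $n$. By Lang's theorem it equals $\sigma s_i-s_i$ for some $s_i\in B(k)$; the solutions over the finite fields have bounded degree because $ns_i$ is rational. Then $a_i=b_i'-s_i$ lies in $B(L_i')$, and $s=\sum a_i$ lies in $B(F)$.

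Choose models $P_i$ of $L_i'$ on which $a_i:P_i\to B$ is \'etale. By \eqref{product}, the subvariety of $\prod P_i$ defined by $\sum a_i=s$ is geometrically irreducible, so it is a model of $N^\sigma$. Let $\Psi_i$ be the bounded function on $B(F)$ obtained by summing $\psi_i$ over the fibres of $a_i$. Then
\[\E_{N^\sigma}\prod_i\psi_i\approx\E_{t_1+\dots+t_4=s}\prod_i\Psi_i(t_i)=\sum_\chi\overline{\chi(s)}\prod_i\E_{B(F)}\Psi_i\chi.\]
By Parseval's identity, the right hand side is $O(\max_\chi|\E_{B(F)}\Psi_2\chi|)$. Since $\E_{B(F)}\Psi_2\chi\approx\E_{L_2'}\psi_2\,\chi(a_2)$, we can take $a=a_2$.
\end{proof}

\subsection{The inverse theorem}
\begin{proposition}\label{ultra}
Let $V$ be an admissible triple over $F$ and suppose that $\Lambda(f,g,h)$ is large.

(1) If all abelian relations are trivial, then $\E_{X'(F)}f$ is large for some cover $X'$ of $X$.

(2) If $F$ has characteristic zero, then $\E_{X'(F)}f\cdot\chi\circ\alpha$ is large for some cover $X'$ of $X$, some abelian morphism $\alpha:X'\to A$ over $F$, and some internal character $\chi$ of $A(F)$.
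\end{proposition}
\begin{proof}
We use the notation of Section \ref{group}. In particular $\E_Kf_Iu$ is large, where $u$ is a function on $K\cap Q$.

(1) By Lemma \ref{local} the point $b_2$ is constant. So $e=0$, and $\E_Kf_I$ is large. Pick $j\in I$ and put $K_0=K\cap\acl(x_{I\setminus\{j\}})$. For suitable models $P\to P_0$ of $K_0\subset K$, every fibre is a cover of $X$ by means of $x_j$. The function $f_{I\setminus\{j\}}$ is constant on the fibres. Hence $f$ has a large average on the fibre over some $F$-point.

(2) \emph{Step 1: descent to $F$.} By (A3) we may enlarge $K$ so that $b_i\in A(kK)$. Choose a finite extension $F'$ of $F$ such that $A$ is defined over $F'$ and $b_i\in A(F'K)$. Replace $A$ by its Weil restriction to $F$. Then $b_i\in A(K)$, and geometrically $b_i$ has been replaced by the tuple of its conjugates over $K$.

Automorphisms of $\Omega$ over $K$ preserve each $Q_i$, so we still have $\acl(b_i)=Q_i$. Their restrictions to $\acl(x_j)$ extend to automorphisms which fix $v_j$, because $F(x_j)$ is closed in $F(v_j)$. So conjugates of abelian points are abelian, and Lemma \ref{local} remains true.

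The loci of the $b_i$ have dimension $e$, and the sum of the first three lies in the negative of the fourth. Hence they are cosets of one connected subgroup $B\subset A$ of dimension $e$, namely their common stabilizer (cf.\ \cite{Z}). They have $F$-points by the Lang--Weil estimate. After a translation, $b$ is a generic point of the group $H$ of Section \ref{covers}.

\emph{Step 2: projection to $B$.} We regard $f_{I_i}$ as a function on $K_i=K\cap\acl(x_{I_i})$ for $i\leq3$, and $u$ as a function on $K_4=K\cap Q$. The algebraic closure of $K_2K_3K_4$ is $\acl(b_1,x_{I_2},x_{I_3})$, which is independent from $K_1$ over $\acl(b_1)$. By Lemma \ref{regularity} (2), the average remains large when we replace $f_{I_1}$ by a function $\psi_1$ on a finite extension of $F(b_1)$, and $K$ by a finite extension of $K_2K_3K_4$. Do the same for $f_{I_3}$, and then for $f_{I_2}$.

We arrive at the situation of Lemma \ref{fourier} with $\psi_4=u$ and $\psi_2=\E(f_{I_2}|L_2)$, where $L_2$ is closed in a function field $K_2'$ which is finite over $F(x_{I_2})$. That lemma and (A2) give a function field $K'=K_2'L_2'$, a point $a\in B(K')$ and a character $\chi$ such that
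\[\E_{K'}f_{I_2}\,\chi(a)\quad\text{is large}.\]
We extend $\chi$ from $B(F)$ to $A(F)$. Pick $j\in I_2$. The point $na-b_2$ is constant, and the points of $A$ over an algebraically closed field form a divisible group. So Lemma \ref{local} gives $a=\alpha+d$, where $\alpha$ is abelian for $v_j$ and $d$ is algebraic over $x_{I_2\setminus\{j\}}$.

\emph{Step 3: passage to a fibre.} Choose models $P\to P_0$ of $K'$ and $K'\cap\acl(x_{I_2\setminus\{j\}})$ whose fibres are covers of $X$, and on which $a:P\to A$ is a morphism. Shrinking them, we may assume that $\alpha$ and $d$ are defined on a variety $\tilde P$ which is finite and surjective over $P_k$, and that $d$ takes finitely many values over each point of $P_0$. As in (1), $f_j\,\chi(a)$ has a large average on the fibre $X'$ over some $F$-point. On a component of the inverse image of $X'$ in $\tilde P$ which dominates $X'$, the point $d$ is constant. Hence $a:X'\to A$ is abelian. If $f_j=\bar f$, we replace $\chi$ by $\bar\chi$.
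\end{proof}

Returning to finite fields, we obtain

\begin{thm}\label{inverse}
For every $M$ there is a constant $C$ with the following property. Let $V$ be an admissible triple over $\Fq$ of complexity at most $M$, let $f,g,h$ be bounded by $1$, and suppose that
\[|\Lambda(f,g,h)|\geq\delta,\qquad q^{-1/C}\leq\delta\leq1/2.\]

(1) If all abelian relations are trivial, then there is a cover $\pi:X'\to X$ over $\Fq$ of complexity at most $C$ with $|\E_{X'(\Fq)}f\circ\pi|\geq\delta^C$.

(2) If the characteristic is greater than $C$, then there are a cover $\pi:X'\to X$, a connected commutative algebraic group $A$ and an abelian morphism $\alpha:X'\to A$, all over $\Fq$ and of complexity at most $C$, and a character $\chi$ of $A(\Fq)$, such that
\[\big|\E_{t\in X'(\Fq)}f(\pi(t))\,\chi(\alpha(t))\big|\geq\delta^C.\]
\end{thm}
\begin{proof}
If either assertion fails for $C=n$, for every $n$, take the ultraproduct of the counterexamples. In case (1), a non-trivial abelian relation for the ultraproduct would give one for almost all $n$. In case (2), $F$ has characteristic zero. So Proposition \ref{ultra} applies. Its conclusion holds for almost all $n$, with a complexity and an exponent independent of $n$. This is a contradiction.
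\end{proof}

\begin{example}
Let $x_1,\dots,x_r$ be regular functions on a variety $V$ of dimension $d$, with $d\leq r\leq2d-1$, and suppose that any $d$ of them are algebraically independent. Then $x=x_1$, $y=(x_2,\dots,x_d)$, $z=(x_{d+1},\dots,x_r)$ is an admissible triple. So, in large characteristic, the average of $\prod f_i(x_i)$ over $V(\Fq)$ is small unless every $f_i$ correlates with a character on a cover of $\mathbb A^1$.
\end{example}

\begin{remark}
The proof gives no explicit value of $C$. The restriction on the characteristic in (2) comes from Section \ref{covers}, and we do not know whether it can be removed.
\end{remark}

\section{Equidistribution of product sets}
\subsection{The criterion}
\begin{thm}\label{equi}
Let $V$ be an admissible triple over $\Fq$ of complexity at most $M$.

(1) If $V$ is Galois independent, then for all $f,g,h$ bounded by $1$ we have
\[|\Lambda(f,g,h)-\E f\cdot\E g\cdot\E h|\leq Cq^{-1/C},\]
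where $C$ depends only on $M$.

(2) If $V$ is not Galois independent, then over infinitely many finite extensions of $\Fq$ there are indicator functions for which this difference is bounded away from zero.
\end{thm}
\begin{proof}
(1) Suppose not, and take an ultraproduct of counterexamples, with $\delta_n=q_n^{-1/n}$. We obtain a Galois independent triple over $F$ for which $\Lambda(f,g,h)-\E f\,\E g\,\E h$ is large. Its abelian relations are trivial, since this holds for each $n$ by Lemma \ref{lang}. Galois independence also shows that $F(x)$ is closed in $F(v)$, and that $\acl(y)\cap\acl(z)$ lies in $k(v)$ and so equals $k$.

Put $\psi=\E(gh|F(x))$ and $c=\E g\,\E h$. We claim that $\psi-c$ has a large average on some cover $X'$ of $X$. If its average on $X$ is large, there is nothing to prove. Otherwise, since $\E_{F(x)}f(\psi-c)$ is large, the function $\psi_0=\psi-\E_{F(x)}\psi$ has a large $L^2$-norm. This says that $\Lambda(\overline{\psi_0},g,h)$ is large, and the claim follows from Proposition \ref{ultra} (1).

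Let $x'$ be a generic point of $X'$ above $x$. By (A2), $K=F(v,x')$ is a function field and $\E_Kgh-\E g\,\E h$ is large. By Galois independence $F(y)$ is closed in $K$. We repeat the argument with $\psi=\E(h|F(y))$ and $c=\E h$, using Lemma \ref{intersection} with $W=k$ in place of Proposition \ref{ultra}. It gives a generic point $y'$ of a cover of $Y$ such that $\E_{K(y')}h-\E h$ is large. But Galois independence implies that $F(z)$ is closed in $K(y')$, so this difference is negligible by (A1). This is a contradiction.

(2) Choose Galois covers of $X_k,Y_k,Z_k$, with groups $\Gamma_1,\Gamma_2,\Gamma_3$, such that the image $\Gamma$ of $G_V$ in $\Gamma_1\times\Gamma_2\times\Gamma_3$ is a proper subgroup. Work over a large finite field over which the covers and their automorphisms are defined, and let $f,g,h$ be the indicator functions of the totally split points. By the Lang--Weil estimate, $\Lambda(f,g,h)$ tends to $1/|\Gamma|$, while $\E f\cdot\E g\cdot\E h$ tends to $1/\prod|\Gamma_i|$.
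\end{proof}

\begin{example}
Let $P:X\times Y\to Z$ be a morphism such that $P(x,\cdot)$ is dominant for generic $x$, and suppose that its graph is Galois independent. If $S_1\subset X(\Fq)$ and $S_2\subset Y(\Fq)$ have densities $\epsilon_1$ and $\epsilon_2$, then the complement of $P(S_1\times S_2)$ in $Z(\Fq)$ has density at most $Cq^{-1/C}/\epsilon_1\epsilon_2$. For polynomials in two variables in large characteristic, an expansion property of this kind was proved in \cite{T}, with an explicit exponent.
\end{example}

\subsection{Collinear triples on cubic hypersurfaces}
\begin{corollary}\label{cubic}
Let $n\geq2$. There is $c>0$ such that, for every smooth cubic hypersurface $S\subset\mathbb P^{n+1}$ over $\Fq$ and all subsets $S_1,S_2,S_3\subset S(\Fq)$, the number of triples of distinct points in $S_1\times S_2\times S_3$ which lie on a line not contained in $S$ is
\[q^{-n}|S_1||S_2||S_3|+O(q^{2n-3c}).\]
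The constants depend only on $n$. In particular, a subset of $S(\Fq)$ with no three collinear points has $O(q^{n-c})$ elements.
\end{corollary}
\begin{proof}
Let $V$ be the variety of all such triples on $S$. It is non-empty by Bertini's theorem, and each of its three projections to $S\times S$ is an open embedding. So $V$ is admissible, and by Theorem \ref{equi} it suffices to prove that it is Galois independent.

We identify $V$ with an open subset of $S\times S$ by means of $(x,y)$. For any fixed $x\in S$ the map $y\mapsto z$ is a birational self-map of $S$. Hence, for every prime divisor $E\subset S_k$, the divisor $E\times S$ dominates $S$ both under $y$ and under $z$. All separable covers pulled back by $y$ or $z$ are therefore unramified along $E\times S$.

The kernel of $G_V\to G_Y\times G_Z$ maps onto a normal subgroup of $G_X$. Let $S'\to S_k$ be a separable cover on which this subgroup acts trivially. Then $S'\times S\to S\times S$ is unramified along every $E\times S$, so $S'\to S_k$ is unramified in codimension one. A smooth hypersurface of dimension at least two is simply connected \cite{SGA2}, so $S'$ is trivial by purity. Thus the image of $G_V$ contains $G_X\times1\times1$. By symmetry it is the whole product.
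\end{proof}

\begin{remark}
The corollary is false for $n=1$. If $S$ is an elliptic curve in Weierstrass form and $S(\Fq)$ has even order, then the complement of a subgroup of index two contains no three collinear points.
\end{remark}

\begin{thebibliography}{SGA2}

\bibitem[BB]{BB}
M. Bays, E. Breuillard, Projective geometries arising from Elekes--Szab\'o problems, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021), 627--681.

\bibitem[BDZ]{BDZ}
M. Bays, J. Dobrowolski, T. Zou, Elekes--Szab\'o for collinearity on cubic surfaces, arXiv:2212.14059.

\bibitem[BHM]{BHM}
M. Bays, M. Hils, R. Moosa, Model theory of compact complex manifolds with an automorphism, Trans. Amer. Math. Soc. 369 (2017), 4485--4516.

\bibitem[BT]{BT}
B. Bukh, J. Tsimerman, Sum-product estimates for rational functions, Proc. Lond. Math. Soc. 104 (2012), 1--26.

\bibitem[CH]{CH}
Z. Chatzidakis, E. Hrushovski, Model theory of difference fields, Trans. Amer. Math. Soc. 351 (1999), 2997--3071.

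\bibitem[CL]{CL}
A. Chevalier, E. Levi, An algebraic hypergraph regularity lemma, arXiv:2204.01158.

\bibitem[CPS]{CPS}
A. Chernikov, Y. Peterzil, S. Starchenko, Model-theoretic Elekes--Szab\'o for stable and o-minimal hypergraphs, Duke Math. J. 173 (2024), 419--512.

\bibitem[CTS]{CTS}
J.-L. Colliot-Th\'el\`ene, A. Skorobogatov, The Brauer--Grothendieck group, Springer, 2021.

\bibitem[ES]{ES}
G. Elekes, E. Szab\'o, How to find groups? (and how to use them in Erd\H{o}s geometry?), Combinatorica 32 (2012), 537--571.

\bibitem[G]{G}
W. T. Gowers, Quasirandom groups, Combin. Probab. Comput. 17 (2008), 363--387.

\bibitem[LW]{LW}
S. Lang, A. Weil, Number of points of varieties in finite fields, Amer. J. Math. 76 (1954), 819--827.

\bibitem[PS]{PS}
A. Pillay, S. Starchenko, Remarks on Tao's algebraic regularity lemma, arXiv:1310.7538.

\bibitem[SGA1]{SGA1}
A. Grothendieck, Rev\^etements \'etales et groupe fondamental, Lecture Notes in Math. 224, Springer, 1971.

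\bibitem[SGA2]{SGA2}
A. Grothendieck, Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux, North-Holland, 1968.

\bibitem[T]{T}
T. Tao, Expanding polynomials over finite fields of large characteristic, and a regularity lemma for definable sets, Contrib. Discrete Math. 10 (2015), 22--98.

\bibitem[Z]{Z}
M. Ziegler, A note on generic types, arXiv:math/0608433.

\end{thebibliography}
\end{document}
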